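\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Big slices versus extreme points]{Big slices versus extreme points
in $L_1$, Banach lattices and von Neumann preduals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed, bounded and convex subset of $L_1$ with the
Krein--Milman property has the Radon--Nikod\'ym property. In particular, the
two properties coincide for closed subspaces of $L_1$. The same holds for
subsets and subspaces of every Banach lattice not containing $c_0$, and of the
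predual of every von Neumann algebra, type III included. Earlier results in
these spaces dealt with the whole space or with the positive cone of $L_1$.
\end{abstract}

\maketitle

\section{Introduction}

A closed, bounded and convex subset $C$ of a Banach space has the
Radon--Nikod\'ym property (RNP) when each of its nonempty closed convex subsets
has slices of arbitrarily small diameter. Asking instead for small nonempty
relatively weakly open sets gives the convex point of continuity property
(CPCP), and asking for an extreme point gives the Krein--Milman property (KMP).
A Banach space has one of these properties if its unit ball does. RNP implies
the other two; see \cite{Bg} and \cite{GGMS} for the general theory.

Becerra Guerrero, L\'opez-P\'erez and Rueda Zoca \cite{BLR} showed how far
apart slices and weakly open sets can be. Every space containing $c_0$ has an
equivalent unit ball with arbitrarily small weakly open subsets in which all
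slices have diameter 2. Their construction starts from a tree in which the
successors of each node converge weakly to that node. The nodes are extreme
points of the resulting convex set, so big slices do not by themselves exclude
extreme points. Whether they always do so after passing to a closed convex
subset is the classical question of whether KMP implies RNP.

A positive answer is known for dual spaces \cite{HM}, Banach lattices
\cite{BT}, preduals of von Neumann algebras \cite{Chu} and spaces isomorphic to
their squares \cite{S1}. These theorems concern the whole space and give no
information on its subspaces. For convex sets, and hence for subspaces, the two
properties are equivalent in spaces with an unconditional finite-dimensional
decomposition, by work of James \cite{Ja} and of Rosenthal and Wessel
\cite{RW}. Schachermayer \cite{S2} proved the equivalence for strongly regular
sets, which include the sets with CPCP. None of this settles the case of $L_1$.
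That space does not embed in a space with an unconditional finite-dimensional
decomposition, and it has subspaces with the Schur property which fail RNP
\cite{BR1} and even have the Daugavet property \cite{KW}. The closest result we
know is due to Argyros and Deliyanni \cite{AD}, who proved the equivalence for
subsets of the positive cone of $L_1$. For recent work on big weakly open sets,
in $L_1$ and in strongly regular spaces, see \cite{Chi} and \cite{LR}.

Here we remove the positivity assumption. Theorem \ref{main} states that KMP
and RNP are equivalent for all closed, bounded and convex subsets of $L_1$, of
any Banach lattice not containing $c_0$, and of the predual of any von Neumann
algebra. Consequently they are equivalent for all closed subspaces of these
spaces (Corollary \ref{subspaces}).

The proof replaces unconditionality by a weaker condition: for suitably placed
terms, every \emph{bounded} subseries of a convergent series converges. In
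Proposition \ref{tree} we show that this condition turns a set failing CPCP
into a set without extreme points. That step adapts the approximate bushes and
their coordinates from \cite{Bo}, \cite{Ja}, \cite{RW} and \cite{AD}; the point
is that the subseries which occur are automatically bounded. Proposition
\ref{L1} verifies the condition in $L_1$ by means of Burkholder's weak type
inequality \cite{Bu}, and Proposition \ref{semi} carries it along
semi-embeddings. Proposition \ref{vN} treats von Neumann algebras. There we
stop with a decreasing sequence of projections, following an idea of Cuculescu
\cite{Cu}. In the presence of a trace, the weak type inequality for martingale
transforms is due to Randrianantoanina \cite{Ra}. We have neither a trace nor a
filtration, and we obtain a substitute in Lemma \ref{weak} by using the Bures
distance.

We finish with some notation. Banach spaces are real, and complex spaces are
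regarded as real ones. We write $B_X$ for the closed unit ball of $X$ and $X^*$
for its dual. A subspace $W$ of $X^*$ is $1$-norming if
$\|x\|=\sup\{\varphi(x):\varphi\in W\cap B_{X^*}\}$ for all $x\in X$. A
semi-embedding is an injective bounded operator $J:X\to Y$ such that $J(B_X)$
is closed; see \cite{BR2}. For finite sequences $s,t$ of positive integers,
$s\leq t$ means that $t$ extends $s$, and $|t|$ is the length of $t$. Whenever
a sequence $\{d_n\}$ in $X$ and a set $A\subset\N$ are given, we put
\begin{equation}\label{sums}
m_n=\sum_{i\leq n}d_i,\qquad a_n=\sum_{i\leq n,\ i\in A}d_i,\qquad m_0=a_0=0 .
\end{equation}

\section{Main result}

A \emph{rule} in a Banach space $X$ is a map $\mathcal Y$ which assigns a
closed finite-codimensional subspace of $X$ to every finite, possibly empty,
sequence of nonempty finite subsets of $X$. A sequence $\{K_n\}$ of nonempty
finite sets \emph{follows} the rule if
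$K_n\subset\mathcal Y(K_1,\ldots,K_{n-1})$ for every $n$. We say that $X$ has
the \emph{subseries property} if there is a rule such that, whenever $\{K_n\}$
follows it, $d_n\in K_n$ and $A\subset\N$, the sums \eqref{sums} satisfy
\begin{equation}\label{S}
\{m_n\}\text{ converges and }\{a_n\}\text{ is bounded}
\quad\Longrightarrow\quad \{a_n\}\text{ converges.}
\end{equation}
Convergence is meant in norm. The property is invariant under isomorphisms and
passes to closed subspaces. An absolutely summable change of the terms does not
affect \eqref{S}, so \eqref{S} also holds if $\dist(d_n,K_n)\leq2^{-n}$.

Our first task is to construct sets without extreme points.

\begin{proposition}\label{tree}
Let $X$ have the subseries property. Then every closed, bounded and convex
subset of $X$ which fails CPCP also fails KMP.
\end{proposition}

\begin{proof}
Such a set contains a nonempty closed convex set $D$ whose nonempty relatively
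weakly open subsets have diameter greater than $4\delta$, for some $\delta>0$.

Let $x\in D$, let $Y$ be a closed finite-codimensional subspace and let
$0<\eta\leq\delta$. The set $\{y\in D:\dist(y-x,Y)<\eta/3\}$ is a relative weak
neighborhood of $x$. Hence $x$ is in the weak closure, and so in the closed
convex hull, of
$$\{y\in D:\dist(y-x,Y)<\eta/3,\ \|y-x\|>2\delta\}.$$
Take a convex combination $\sum_j\beta_jx_j$ of points of this set at distance
less than $\eta/3$ from $x$. Take $u_j\in Y$ with $\|x_j-x-u_j\|<\eta/3$, and
put $e_j=u_j-\sum_i\beta_iu_i$. Then
\begin{equation}\label{split}
e_j\in Y,\qquad \sum_j\beta_je_j=0,\qquad \|x_j-x-e_j\|<\eta,\qquad
\|e_j\|>\delta .
\end{equation}

We use \eqref{split} to build a finitely branching tree $T$ and points
$x_t\in D$ for $t\in T$. Start with any $x_\emptyset\in D$, and split the nodes
$t_1=\emptyset,t_2,\ldots$ one at a time, in the order in which they are
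created. At step $n$ apply \eqref{split} to $x_{t_n}$, with $\eta=2^{-n}\delta$
and with a subspace $Y_n$ specified below. This gives a finite set $I_n$ of
immediate successors of $t_n$, and $x_s$, $e_s$, $\beta_s$ for $s\in I_n$. Put
$$r_s=x_s-x_{t_n}-e_s\quad(s\in I_n),\qquad
F_n=\operatorname{span}\{e_s:s\in I_n\}.$$
Let $K_n$ be a finite $2^{-n}$-net in the convex hull of
$\{0\}\cup\{e_s:s\in I_n\}$. Let $\Psi_n\subset B_{X^*}$ be a finite set with
$\|u\|\leq2\max_{\psi\in\Psi_n}\psi(u)$ for $u\in F_1+\cdots+F_n$. The subspace
$Y_n$ is the intersection of $\mathcal Y(K_1,\ldots,K_{n-1})$ with the kernels
of the members of $\Psi_1,\ldots,\Psi_{n-1}$, where $\mathcal Y$ is the rule
given by the subseries property.

Thus $\{K_n\}$ follows the rule. Also $\|u\|\leq2\|u+v\|$ if
$u\in F_1+\cdots+F_n$ and $v\in\operatorname{span}\bigcup_{i>n}F_i$. So
$\{F_n\}$ is a finite-dimensional decomposition of its closed linear span $Z$.
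The coordinate projections $Q_n:Z\to F_n$ are uniformly bounded and tend to $0$
pointwise, hence uniformly on compact sets.

Let $P$ be the compact convex set of all $\lambda\in[0,1]^T$ such that
$\lambda_\emptyset=1$ and $\lambda_{t_n}=\sum_{s\in I_n}\lambda_s$ for every
$n$. For $\lambda\in P$ define
$$d_n(\lambda)=\sum_{s\in I_n}\lambda_se_s,\qquad
R(\lambda)=x_\emptyset+\sum_{n=1}^\infty\sum_{s\in I_n}\lambda_sr_s .$$
The last series converges uniformly, so $R$ is affine and norm continuous on
$P$. By induction on $N$, the vector
$x_\emptyset+\sum_{n\leq N}\sum_{s\in I_n}\lambda_s(x_s-x_{t_n})$ equals the
convex combination $\sum\lambda_sx_s$, taken over the nodes which have been
created but not split after $N$ steps. Therefore
\begin{equation}\label{near}
\dist\Big(R(\lambda)+\sum_{n\leq N}d_n(\lambda),\,D\Big)\leq2^{-N}\delta .
\end{equation}
In particular, $\sum_nd_n(\lambda)$ has bounded partial sums for every
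$\lambda\in P$. Let $P_0$ be the set of those $\lambda\in P$ for which this
series converges, call its sum $S(\lambda)$, and put
$$K=\{R(\lambda)+S(\lambda):\lambda\in P_0\}.$$

The set $K$ is convex, and $K\subset D$ by \eqref{near}. It is nonempty, since
$\lambda_t=\prod_{\emptyset\neq s\leq t}\beta_s$ gives $d_n(\lambda)=0$ for all
$n$. To see that it is closed, suppose that $R(\lambda^j)+S(\lambda^j)\to x$
with $\lambda^j\in P_0$. We may assume that $\lambda^j\to\lambda\in P$. Then
$S(\lambda^j)\to z:=x-R(\lambda)$, so $z\in Z$ and
$Q_nz=\lim_jd_n(\lambda^j)=d_n(\lambda)$. Hence $\lambda\in P_0$,
$z=S(\lambda)$ and $x\in K$.

Suppose now that $x=R(\lambda)+S(\lambda)$ is an extreme point of $K$. For
$t\in T$ with $\lambda_t>0$, define $\lambda^{[t]}\in P$ by
$\lambda^{[t]}_s=1$ if $s\leq t$, by $\lambda^{[t]}_s=\lambda_s/\lambda_t$ if
$s\geq t$, and by $\lambda^{[t]}_s=0$ otherwise. Let $A=\{n:t_n\geq t\}$. Apart
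from the finitely many $n$ with $t_n<t$, the vector
$\lambda_td_n(\lambda^{[t]})$ equals $d_n(\lambda)$ if $n\in A$ and $0$ if
$n\notin A$. So $\sum_{n\in A}d_n(\lambda)$ has bounded partial sums. Since
$\dist(d_n(\lambda),K_n)\leq2^{-n}$, it converges by \eqref{S}. This means that
$\lambda^{[t]}\in P_0$.

For each $k$, $\lambda$ is the convex combination $\sum\lambda_t\lambda^{[t]}$
over the nodes $t$ with $|t|=k$ and $\lambda_t>0$. As $x$ is extreme, it
follows that $x=R(\lambda^{[t]})+S(\lambda^{[t]})$ whenever $\lambda_t>0$.
Choose $s_k\in T$ with $|s_k|=k$ and $\lambda_{s_k}>0$, and let $n_k$ be such
that $s_k\in I_{n_k}$. Then $n_k\to\infty$, and the vectors
$$z_k=S(\lambda^{[s_k]})-S(\lambda)=R(\lambda)-R(\lambda^{[s_k]})$$
lie in the compact set $Z\cap(R(P)-R(P))$. Hence
$e_{s_k}-d_{n_k}(\lambda)=Q_{n_k}z_k\to0$. But $d_n(\lambda)\to0$ and
$\|e_{s_k}\|>\delta$, a contradiction.
\end{proof}

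We next check the subseries property in $L_1$. This case is contained in
Proposition \ref{vN}, but it has a short proof which is also the model for the
general one. The martingale fact behind it is an analogue of Smirnov's theorem
on integrable conjugate functions, and we claim no novelty for that fact.

\begin{proposition}\label{L1}
If $\Prob$ is a probability measure, then $L_1(\Prob)$ has the subseries
property.
\end{proposition}

\begin{proof}
Given finite sets $K_1,K_2,\ldots$, choose successively finite
$\sigma$-algebras $\mathcal F_0\subset\mathcal F_1\subset\cdots$, with
conditional expectations $\E_n$, such that $\|d-\E_nd\|_1\leq2^{-n}$ for
$d\in K_n$. The rule is $\mathcal Y(K_1,\ldots,K_{n-1})=\ker\E_{n-1}$. After
replacing $d_n$ by $\E_nd_n$, it suffices to prove \eqref{S} for a martingale
difference sequence $\{d_n\}$.

The $L_1$-bounded martingale $\{a_n\}$ converges almost everywhere to some
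$a\in L_1$. Fix $k$ and $\ell>0$, and put
$\delta_k=\sup_{n>k}\|m_n-m_k\|_1$. Let $\tau$ be the first $n>k$ such that
$|a_n-a_k|>\ell$ or $|m_n-m_k|>\ell$. The weak type maximal inequalities of
Doob for martingales and of Burkholder \cite{Bu} for their transforms give
$$\ell\,\Prob(\tau<\infty)\leq C\delta_k,$$
where $C$ is an absolute constant. On $\{\tau<\infty\}$ we have
$|a_\tau-a_k|\leq\ell+|d_\tau|\leq2\ell+|m_\tau-m_k|$. By optional stopping and
Fatou's lemma,
$$\|(a_\tau-a_k)\chi_{\{\tau<\infty\}}\|_1\leq(2C+1)\delta_k .$$
So the stopped martingale $\{a_{n\wedge\tau}-a_k\}_{n\geq k}$ is dominated by
an integrable function, and $\E_k$ annihilates its limit. It follows that
$$\|\E_k((a-a_k)\chi_{\{\tau=\infty\}})\|_1\leq(2C+1)\delta_k .$$
Letting $\ell\to\infty$ we get $\|\E_ka-a_k\|_1\leq(2C+1)\delta_k$. Finally
$\delta_k\to0$ and $\E_ka\to a$ in $L_1$, so $a_k\to a$ in $L_1$.
\end{proof}

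In other spaces we will first find a candidate for the limit of $\{a_n\}$, and
then obtain norm convergence from the following lemma.

\begin{lemma}\label{norming}
Let $X$ be separable and let $W\subset X^*$ be a $1$-norming subspace. To all
finite sets $K_1,\ldots,K_n\subset X$ one can assign a finite set
$\Phi_n=\Phi(K_1,\ldots,K_n)\subset W\cap B_{X^*}$ with the following property.
If $d_n\in K_n$, $A\subset\N$ and $a\in X$ satisfy $\varphi(a)=\varphi(a_n)$
for all $n$ and all $\varphi\in\Phi_n$, then $a_n\to a$.
\end{lemma}

\begin{proof}
Let $\{z_j\}$ be dense in $X$. The sets $K_1,\ldots,K_n$ allow only finitely
many values $v$ of $a_n$. Choose $\Phi_n$ so that
$\|v-z_j\|\leq\max_{\varphi\in\Phi_n}\varphi(v-z_j)+1/n$ for all these $v$ and
all $j\leq n$. Then $\|a_n-z_j\|\leq\|a-z_j\|+1/n$ for $j\leq n$. Hence
$\limsup_n\|a_n-a\|\leq2\|a-z_j\|$ for every $j$.
\end{proof}

\begin{proposition}\label{semi}
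Let $X$ be separable and let $J:X\to Y$ be a semi-embedding. If $Y$ has the
subseries property, then so does $X$.
\end{proposition}

\begin{proof}
If $\|x\|>1$, then $Jx$ can be separated from the closed convex set $J(B_X)$.
So $W=J^*(Y^*)$ is $1$-norming. Take the sets $\Phi_n$ of Lemma \ref{norming}
and the rule $\mathcal Y$ of $Y$. The rule in $X$ is the intersection of
$J^{-1}\mathcal Y(JK_1,\ldots,JK_{n-1})$ with the kernels of the members of
$\Phi_1,\ldots,\Phi_{n-1}$.

Under the hypotheses of \eqref{S}, the sequence $\{Ja_n\}$ converges. Since
$\{a_n\}$ is bounded and $J(B_X)$ is closed, the limit is $Ja$ for some
$a\in X$. For $\varphi\in\Phi_n$ we get
$\varphi(a)=\lim_N\varphi(a_N)=\varphi(a_n)$, and Lemma \ref{norming} applies.
\end{proof}

We turn to von Neumann algebras, for which we use \cite{Sa} and \cite{Ta}. Let
$M$ be a von Neumann algebra with a faithful normal state $\omega$, and let $X$
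be the space of hermitian normal functionals on $M$. The dual of $X$ is the
self-adjoint part of $M$. Fix $\ell>0$ and put $\sigma=\ell\omega$. If $q$ is a
projection and $x,x'\in X$, we say that $x\leq x'$ \emph{on} $q$ when $x'-x$ is
positive on $qMq$. We denote by $\|x\|_q$ the norm of the restriction of $x$ to
$qMq$. Order bounds and inverses of elements of $qMq$ refer to that algebra,
whose unit is $q$.

Two functions will measure the size of a functional. The first one is
$$H_q(x)=\max\{x(\gamma)-\sigma(\gamma^2):\gamma=\gamma^*\in qMq,\
\|\gamma\|\leq1\}\geq0 .$$
The maximum is attained, because $\gamma\mapsto\sigma(\gamma^2)$ is weak$^*$
lower semicontinuous. Applying the definition to $\gamma/t$, for a self-adjoint
$\gamma\in qMq$, gives
\begin{equation}\label{scale}
x(\gamma)\leq tH_q(x)+\sigma(\gamma^2)/t\qquad(t>0,\ t\geq\|\gamma\|).
\end{equation}

\begin{lemma}\label{H}
Let $q'\leq q$ be projections, $p=q-q'$ and $x,d\in X$. Suppose that the
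maximum $H_q(x)$ is attained at $\gamma_0$ and that $d(\gamma_0)=0$. Then
$$H_{q'}(x+d)+\|x+d\|_p\leq H_q(x)+2H_q(d)+\sigma(p).$$
\end{lemma}

\begin{proof}
Let $\gamma_0+\gamma$ be a self-adjoint contraction in $qMq$, so that
$\|\gamma\|\leq2$. The quadratic function
$t\mapsto x(\gamma_0+t\gamma)-\sigma((\gamma_0+t\gamma)^2)$ attains its maximum
over $[0,1]$ at $0$. So its value at $1$ is at most $H_q(x)-\sigma(\gamma^2)$.
Adding $d(\gamma_0+\gamma)=d(\gamma)$ and using \eqref{scale} with $t=2$, we
get $H_q(x+d)\leq H_q(x)+2H_q(d)$. On the other hand, testing on sums of a
contraction in $q'Mq'$ and a contraction in $pMp$ gives
$H_q(x+d)\geq H_{q'}(x+d)+\|x+d\|_p-\sigma(p)$.
\end{proof}

To define the second function, say that $\rho\in X$ is \emph{balanced on} $q$
if $\sigma/4\leq\rho\leq4\sigma$ on $q$. Sakai's Radon--Nikod\'ym theorem
\cite[Theorem 1.24.3]{Sa} says that if $\psi\leq\rho$ are normal positive
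functionals, then $\psi=\rho(h\,\cdot\,h)$ for some $0\leq h\leq1$. So, if
$\rho$ is balanced on $q$, there is $y\in qMq$ with $0\leq y\leq2$ and
$$\rho(yzy)=\sigma(z)\qquad(z\in qMq).$$
We call $y$ the \emph{root} of $\rho$ on $q$. If $e\leq q$ is the spectral
projection of $y$ for $[0,c]$, then
$\sigma(e)=\rho(yey)\leq4c^2\sigma(e)$. As $\sigma$ is faithful, this shows
that $y\geq1/2$. For every positive invertible $w\in qMq$, expanding the last
term below gives
\begin{equation}\label{identity}
\rho(w)+\sigma(w^{-1})=2\rho(y)+\rho\big((w-y)w^{-1}(w-y)\big).
\end{equation}
In particular $y$ is unique, being the only minimizer of the left-hand side.
Define
\begin{equation}\label{B}
B_q(\rho)=\rho(q)+\sigma(q)-2\rho(y)=\rho(q-y)+\sigma(q-y^{-1}).
\end{equation}
This is the square of the Bures distance \cite{Bur} between $\rho$ and $\sigma$
on $qMq$. The variational description in \eqref{identity} goes back to Alberti
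\cite{Al}, and the use of the commutant in the next proof to Uhlmann \cite{Uh}.
What matters for us is that the loss in $B_q$ caused by removing a projection
is linear in the mass of that projection, although nothing is assumed to
commute.

\begin{lemma}\label{step}
Let $q'\leq q$ be projections, $p=q-q'$ and $\rho,d\in X$. Suppose that $\rho$
is balanced on $q$ with root $y$, that $\rho+d$ is balanced on $q'$, and that
$d(q)=d(y)=0$. Let $\nu$ be a positive functional on $qMq$ such that
$\nu(q')=0$ and $\rho+d+\nu\geq0$ on $q$. Then
$$B_{q'}(\rho+d)\geq
B_q(\rho)+\tfrac1{16}H_q(d)-4\|\nu\|-2\sigma(p)-2(\rho+d)(p).$$
\end{lemma}

\begin{proof}
Put $\rho'=\rho+d+\nu$ and let $y'$ be the root of $\rho+d$ on $q'$. Note that
$\rho'=\rho+d$ on $q'Mq'$. Represent $qMq$ unitally on a Hilbert space so that
$\rho'$ and $\sigma$ are given by vectors $\xi$ and $\eta$. For $z\in qMq$ we
have $\rho'(y'zy')=\sigma(q'zq')$. Hence $zq'\eta\mapsto zy'\xi$ extends to a
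partial isometry $v$ commuting with $qMq$. The vector $\eta'=v\eta$ satisfies
$q'\eta'=y'\xi$ and $\|z\eta'\|\leq\|z\eta\|$ for all $z\in qMq$. So, for every
positive invertible $w\in qMq$,
\begin{align*}
2\rho'(y')=2\langle q'\eta',\xi\rangle
&=2\langle w^{-1/2}\eta',w^{1/2}\xi\rangle-2\langle p\eta',p\xi\rangle\\
&\leq\sigma(w^{-1})+\rho'(w)+\sigma(p)+\rho'(p).
\end{align*}
Let $H_q(d)$ be attained at $\gamma$, and take $w=y-\gamma/16$. Then
$1/4\leq w\leq3$, and \eqref{identity} gives
$\rho(w)+\sigma(w^{-1})\leq2\rho(y)+\sigma(\gamma^2)/16$. Moreover
$d(w)=-d(\gamma)/16$ and $\nu(w)+\nu(p)\leq4\|\nu\|$. Therefore
$$2(\rho+d)(y')\leq
2\rho(y)-\tfrac1{16}H_q(d)+4\|\nu\|+\sigma(p)+(\rho+d)(p).$$
Since $(\rho+d)(q')+\sigma(q')=\rho(q)+\sigma(q)-(\rho+d)(p)-\sigma(p)$, the
result follows from \eqref{B}.
\end{proof}

Call a self-adjoint $\varphi\in M$ \emph{small} if $\|\varphi\|\leq1/5$ and
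$\omega(\varphi z\varphi)\leq\omega(z)/25$ for all $z\geq0$. In that case
$\omega(\varphi^jz\varphi^j)^{1/2}\leq5^{-j}\omega(z)^{1/2}$ for all $j$. The
triangle inequality for the seminorm $u\mapsto\omega(u^*zu)^{1/2}$, applied to
$(1-\varphi)^{-1}=\sum_{j\geq0}\varphi^j$, shows that the functional
$$\theta_\varphi(z)=\sigma\big((1-\varphi)^{-1}z(1-\varphi)^{-1}\big)$$
satisfies $\sigma/2\leq\theta_\varphi\leq2\sigma$. Its root on $1$ is
$1-\varphi$.

We now describe the substitute for the stopping time in Proposition \ref{L1}.
Put $L=300$. Let $\{d_n\}\subset X$ and $A\subset\N$ be given, with sums $m_n$
and $a_n$ as in \eqref{sums}. To \emph{cut} a projection $q$ by $x\in X$ means
to replace $q$ by $q-e$, where $e$ is the support of the negative part of the
restriction of $x$ to $qMq$. Then $x\geq0$ on $q-e$ and $x(e)\leq0$. Start with
$q_0=1$, and obtain $q_n$ by cutting $q_{n-1}$ successively by
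$$\sigma/2+m_n,\qquad \sigma/2-m_n,\qquad L\sigma+a_n,\qquad L\sigma-a_n .$$
Thus
\begin{equation}\label{dom}
\pm m_n\leq\sigma/2\quad\text{and}\quad\pm a_n\leq L\sigma
\quad\text{on }q_n .
\end{equation}
Put $p_n=q_{n-1}-q_n$, and choose a self-adjoint contraction $s_n\in p_nMp_n$
with $m_n(s_n)=\|m_n\|_{p_n}$. Choose also a point $\gamma_n$ where
$H_{q_n}(a_n)$ is attained. These choices are made once and for all, as
functions of $d_1,\ldots,d_n$ and $A\cap\{1,\ldots,n\}$.

Let $\varphi$ be small. By \eqref{dom}, both $\sigma+m_n$ and
$\theta_\varphi+a_n/(4L)$ are balanced on $q_n$. Let $\Gamma_n(\varphi)$ be the
finite set consisting of their two roots on $q_n$ and of
$q_n,\gamma_n,s_1,\ldots,s_n$. It depends only on $\sigma$, $\varphi$,
$d_1,\ldots,d_n$ and $A\cap\{1,\ldots,n\}$. Note that the projections $q_n$ do
not depend on $\varphi$.

\begin{lemma}\label{weak}
Let $\varphi$ be small and $0<\delta\leq1$. Suppose that $\|m_N\|\leq\delta$
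and that $d_n$ vanishes on $\Gamma_{n-1}(\varphi)$ for $1\leq n\leq N$. Then
$$\sigma(1-q_N)\leq6\delta\qquad\text{and}\qquad
a_N(q_N\varphi q_N)\geq-(10^5+\|a_N\|)\sqrt\delta .$$
\end{lemma}

\begin{proof}
All sums below run over $1\leq n\leq N$. Put
$$\mu_n=\|m_n\|_{p_n},\quad \alpha_n=\|a_n\|_{p_n},\quad
h_n=H_{q_{n-1}}(d_n),\quad c=\sum\sigma(p_n)=\sigma(1-q_N).$$
The $s_n$ have orthogonal supports and $m_n(s_n)=m_N(s_n)$, so
\begin{equation}\label{mu}
\sum\mu_n=m_N\Big(\sum s_n\Big)\leq\delta .
\end{equation}
Let $e_1,\ldots,e_4$ be the mutually orthogonal projections removed at step
$n$. Then $\sigma(e_1+e_2)\leq2m_n(e_2-e_1)\leq2\mu_n$ and
$L\sigma(e_3+e_4)\leq a_n(e_4-e_3)\leq\alpha_n$. Hence
\begin{equation}\label{c}
c\leq2\delta+\frac1L\sum\alpha_n .
\end{equation}
Let $\nu_n$ be the negative part of the restriction of $\sigma/2+m_n$ to
$q_{n-1}Mq_{n-1}$. Its support is $e_1$, so $\nu_n(q_n)=0$ and
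$\|\nu_n\|\leq-m_n(e_1)\leq\mu_n$.

Apply Lemma \ref{step} with $q=q_{n-1}$, $q'=q_n$, $\rho=\sigma+m_{n-1}$,
$d=d_n$ and $\nu=\nu_n$. It gives
$$B_{q_n}(\sigma+m_n)\geq
B_{q_{n-1}}(\sigma+m_{n-1})+h_n/16-6\mu_n-4\sigma(p_n).$$
We have $B_1(\sigma)=0$. If $y$ is the root of $\sigma+m_N$ on $q_N$, then
$\|q_N-y\|\leq1$ and $y+y^{-1}\geq2q_N$, so
$$B_{q_N}(\sigma+m_N)=m_N(q_N-y)+\sigma(2q_N-y-y^{-1})\leq\delta .$$
Summing over $n$ and using \eqref{mu}, we obtain
$\sum h_n\leq16(7\delta+4c)$.

Next apply Lemma \ref{H} with $x=a_{n-1}$ and $d=a_n-a_{n-1}\in\{0,d_n\}$.
Summing over $n$ gives
$$H_{q_N}(a_N)+\sum\alpha_n\leq2\sum h_n+c\leq224\delta+129c .$$
Together with \eqref{c} this yields $c\leq3\delta+c/2$. So $c\leq6\delta$,
which is the first assertion, and
\begin{equation}\label{Ha}
H_{q_N}(a_N)+\sum\alpha_n\leq1000\delta .
\end{equation}

For the second assertion, put $\theta=\theta_\varphi$ and
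$\rho_n=\theta+a_n/(4L)$. We claim that $\rho_n+\nu_n/(4L)\geq0$ on $q_{n-1}$.
This is clear if $n\notin A$. If $n\in A$, then on $q_{n-1}$ we have
$$\rho_n+\frac{\nu_n}{4L}
=\rho_{n-1}-\frac{\sigma/2+m_{n-1}}{4L}+\frac{\sigma/2+m_n+\nu_n}{4L}
\geq\frac\sigma4-\frac\sigma{4L}\geq0 .$$
So Lemma \ref{step} applies with $\rho=\rho_{n-1}$, $d=\rho_n-\rho_{n-1}$ and
$\nu=\nu_n/(4L)$. We discard the term $H_q(d)$, use
$\rho_n(p_n)\leq2\sigma(p_n)+\alpha_n/(4L)$ and sum over $n$. This gives
\begin{equation}\label{lower}
B_{q_N}(\rho_N)\geq B_1(\theta)-\frac\delta L-6c-\frac1{2L}\sum\alpha_n
\geq B_1(\theta)-40\delta .
\end{equation}
Write $q=q_N$, let $y$ now be the root of $\rho_N$ on $q$, and put $\psi=q-y$
and $w=1-\psi\in M$. Then $\|\psi\|\leq1$, $1/2\leq w\leq2$ and
$1-w^{-1}=q-y^{-1}$. By \eqref{B}, and by \eqref{identity} applied to $\theta$
on $1$,
\begin{align*}
B_q(\rho_N)-\frac{a_N(\psi)}{4L}&=\theta(1-w)+\sigma(1-w^{-1})\\
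&=B_1(\theta)-\theta\big((\varphi-\psi)w^{-1}(\varphi-\psi)\big)
\leq B_1(\theta)-\tfrac14\sigma\big((\varphi-\psi)^2\big).
\end{align*}
Comparing with \eqref{lower}, we find that
\begin{equation}\label{psi}
a_N(\psi)\geq-160L\delta,\qquad
\sigma\big((\varphi-\psi)^2\big)\leq160\delta+\|a_N\|/L .
\end{equation}

It remains to replace $\psi$ by $q\varphi q$. As $\varphi$ is small and
$\varphi-q\varphi q=(1-q)\varphi+q\varphi(1-q)$, we have
$\sigma((\varphi-q\varphi q)^2)^{1/2}\leq\frac25\sqrt c$. So the element
$\gamma=\psi-q\varphi q$ of $qMq$ satisfies $\|\gamma\|\leq2$ and
$\sigma(\gamma^2)\leq322\delta+\|a_N\|$. By \eqref{scale} with
$t=2/\sqrt\delta$ and by \eqref{Ha},
$$a_N(\gamma)\leq(2161+\|a_N\|)\sqrt\delta .$$
Since $a_N(q\varphi q)=a_N(\psi)-a_N(\gamma)$, the first inequality in
\eqref{psi} finishes the proof.
\end{proof}

\begin{proposition}\label{vN}
Every separable closed subspace of the predual of a von Neumann algebra has the
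subseries property.
\end{proposition}

\begin{proof}
As a real space, the predual of $M$ is isomorphic to the hermitian part of the
predual of $M\oplus M$. So it is enough to consider a separable space $Z$ of
hermitian normal functionals. Take a separable unital $C^*$-subalgebra
$\mathcal A$ which norms $Z$, and a positive functional $\psi$ such that each
member $z$ of some dense sequence in $Z$ satisfies $\pm z\leq C_z\psi$ for a
constant $C_z$. Restriction to $\mathcal A$ embeds $Z$ isometrically in the
predual of $\pi_\psi(\mathcal A)''$, where $\pi_\psi$ is the GNS representation
of $\psi|_{\mathcal A}$. This algebra acts on a separable Hilbert space. We may
therefore assume that $M$ has separable predual, and hence a faithful normal
state $\omega$, and prove the subseries property for the space $X$ above.

Let $W$ be the space of self-adjoint elements of $M$ which are entire analytic
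for the modular group of $\omega$. The entire analytic elements form a
weak$^*$ dense $*$-subalgebra \cite[Chapter VIII]{Ta}, so $W$ is $1$-norming by
Kaplansky's density theorem. If $\xi$ is the GNS vector of $\omega$ and
$\varphi\in W$, then $\varphi\xi=\varphi'\xi$ for some $\varphi'$ in the
commutant. Hence $\omega(\varphi z\varphi)\leq\|\varphi'\|^2\omega(z)$ for
$z\geq0$, and we can fix $\varepsilon_\varphi>0$ such that
$\pm\varepsilon_\varphi\varphi$ are small. Recall also that, for each $x\in X$
and for projections $q$,
\begin{equation}\label{ac}
\sup_{\|z\|\leq1}|x(z-qzq)|\to0\quad\text{as}\quad\omega(1-q)\to0 .
\end{equation}

Given finite sets $K_1,\ldots,K_k$, let $\Phi_k\subset W$ be as in Lemma
\ref{norming}. Choose $\ell_k\geq k$ so large that the supremum in \eqref{ac}
is at most $1/k$ whenever $\omega(1-q)\leq6/\ell_k$ and $x$ is one of the
finitely many possible values of $a_k$. We will run the construction preceding
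Lemma \ref{weak} \emph{from time $k$}. This means that we apply it with
$\sigma=\ell_k\omega$ to the sequence $d_{k+1},d_{k+2},\ldots$, so that the
sums are $m_n-m_k$ and $a_n-a_k$. Denote the resulting projections and finite
sets by $q_n^k$ and $\Gamma_n^k(\cdot)$, for $n\geq k$.

Let $\mathcal Y(K_1,\ldots,K_{n-1})$ consist of the functionals which vanish on
$\Phi_1,\ldots,\Phi_{n-1}$ and on all the sets
$$\Gamma^k_{n-1}(\pm\varepsilon_\varphi\varphi),\qquad 1\leq k<n,\quad
\varphi\in\Phi_1\cup\cdots\cup\Phi_k,$$
arising from any choice of $d_i\in K_i$ for $i<n$ and of
$A\cap\{1,\ldots,n-1\}$. These are finitely many conditions, so $\mathcal Y$ is
a rule.

Suppose that $\{K_n\}$ follows this rule, that $d_n\in K_n$, that $\{m_n\}$
converges and that $\|a_n\|\leq r$ for all $n$. Take positive numbers
$\delta_k\to0$ with $\|m_N-m_k\|\leq\delta_k$ for $N>k$. Let $u\in M^*$ be a
weak$^*$ cluster point of $\{a_n\}$, and let $a\in X$ be its normal part
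\cite[Theorem III.2.14]{Ta}. By Lemma \ref{norming}, it suffices to prove that
$a(\varphi)=a_j(\varphi)$ for every $j$ and every $\varphi\in\Phi_j$.

Fix such $j$ and $\varphi$, and let $k\geq j$ satisfy $\delta_k\leq1$. Lemma
\ref{weak}, applied from time $k$ to both $\pm\varepsilon_\varphi\varphi$,
gives for every $N>k$
$$\omega(1-q^k_N)\leq6/\ell_k,\qquad
|(a_N-a_k)(q_N^k\varphi q_N^k)|\leq
\eta_k:=\varepsilon_\varphi^{-1}(10^5+2r)\sqrt{\delta_k}.$$
The projections $q_N^k$ decrease to a projection $q^k$ with
$\omega(1-q^k)\leq6/\ell_k$. The self-adjoint elements
$z_N=q_N^k\varphi q_N^k-q^k\varphi q^k$ belong to $q_N^kMq_N^k$ and tend
strongly to $0$. By \eqref{dom},
$$|(a_N-a_k)(z_N)|\leq L\ell_k\,\omega(|z_N|)
\leq L\ell_k\,\omega(z_N^2)^{1/2}\to0\qquad(N\to\infty).$$
Hence $|(u-a_k)(q^k\varphi q^k)|\leq\eta_k$. Again by \eqref{dom}, we have
$\pm(u-a_k)\leq L\ell_k\omega$ on $q^k$, so $u(q^k\,\cdot\,q^k)$ is normal. The
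functional $(u-a)(q^k\,\cdot\,q^k)$ is then both normal and singular, and
therefore zero. Thus $|(a-a_k)(q^k\varphi q^k)|\leq\eta_k$. The rule gives
$a_k(\varphi)=a_j(\varphi)$, so the choice of $\ell_k$ yields
$$|a(q^k\varphi q^k)-a_j(\varphi)|\leq\eta_k+1/k .$$
Letting $k\to\infty$ and applying \eqref{ac} to $a$, we conclude that
$a(\varphi)=a_j(\varphi)$.
\end{proof}

All the pieces of the main theorem are now in place.

\begin{theorem}\label{main}
Let $X$ be one of the following spaces:
\begin{enumerate}
\item[i)] $L_1(\mu)$ or, more generally, a Banach lattice containing no
isomorphic copy of $c_0$;
\item[ii)] the predual of a von Neumann algebra;
\item[iii)] a separable Banach space which semi-embeds in the predual of a von
Neumann algebra.
\end{enumerate}
Then a closed, bounded and convex subset of $X$ has KMP if and only if it has
RNP.
\end{theorem}

\begin{proof}
We first check that every separable closed subspace of $X$ has the subseries
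property. In case ii) this is Proposition \ref{vN}. In case iii) we apply
Proposition \ref{vN} to the closure of the range of the semi-embedding, and
then Proposition \ref{semi}.

In case i), the subspace lies in a separable closed sublattice $E$. Since $E$
does not contain $c_0$, its norm bounded increasing sequences converge
\cite[Theorem 1.c.4]{LT}. So $E$ is order continuous, and it has a weak unit.
By \cite[Theorem 1.b.14]{LT}, it can be identified with an ideal of
$L_1(\Prob)$ for some probability $\Prob$, with continuous inclusion. Suppose
that $f_n\in B_E$ and $f_n\to f$ in $L_1(\Prob)$. Passing to a subsequence, we
may assume convergence almost everywhere. The functions $\inf_{j\geq n}|f_j|$
belong to $B_E$ and increase to $|f|$, so $f\in B_E$. Thus the inclusion is a
semi-embedding, and Propositions \ref{L1} and \ref{semi} apply.

Now let $C\subset X$ be closed, bounded and convex. RNP always implies KMP, and
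RNP is separably determined \cite{Bg}. So we may assume that $C$ is separable
and has KMP, and we must show that it has RNP. By Proposition \ref{tree},
applied in the closed linear span of $C$, the set $C$ has CPCP. Every nonempty
relatively weakly open subset of a bounded convex set contains a convex
combination of slices \cite[Lemma II.1]{GGMS}. Hence $C$ is strongly regular,
that is, each of its nonempty convex subsets has convex combinations of slices
of arbitrarily small diameter. Schachermayer's theorem \cite{S2} states that a
strongly regular closed, bounded and convex set with KMP has RNP, and this
completes the proof.
\end{proof}

Applying the theorem to unit balls gives the statement for subspaces.

\begin{corollary}\label{subspaces}
Let $Y$ be isomorphic to a closed subspace of $L_1(\mu)$, of a Banach lattice
not containing $c_0$, or of the predual of a von Neumann algebra, for instance
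the dual of a $C^*$-algebra. Then $Y$ has KMP if and only if it has RNP. In
particular, if every slice of $B_Y$ has diameter $2$, then $B_Y$ contains a
nonempty closed convex set without extreme points.
\end{corollary}

Case iii) also covers spaces of vector-valued functions.

\begin{corollary}\label{bochner}
If $Y$ is a separable dual space, then KMP and RNP are equivalent for closed,
bounded and convex subsets of $L_1([0,1];Y)$.
\end{corollary}

\begin{proof}
Let $\{z_k\}$ be dense in the unit ball of a predual of $Y$, and define
$J:L_1([0,1];Y)\to L_1([0,1]\times\N)$ by
$Jf(t,k)=2^{-k}\langle f(t),z_k\rangle$. This operator is bounded and
injective. Suppose that $\|f_n\|\leq1$ and $Jf_n\to g$, where we may assume
convergence almost everywhere. By weak$^*$ compactness, for almost every $t$
there is $f(t)\in Y$ with $2^{-k}\langle f(t),z_k\rangle=g(t,k)$ for all $k$
and $\|f(t)\|\leq\liminf_n\|f_n(t)\|$. The function $f$ is measurable by
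Pettis' theorem, and $\|f\|\leq1$ by Fatou's lemma. So $J$ is a semi-embedding
and Theorem \ref{main} applies.
\end{proof}

Two natural classes are not reached by our argument. The absence of $c_0$ was
used to keep the limit of a bounded subseries inside the lattice, and we do not
know whether Theorem \ref{main} holds in every order continuous Banach lattice,
or even in $c_0(L_1)$. In Proposition \ref{vN} the candidate limit came from
the projection onto the normal functionals. Such a projection exists in every
space which is an $L$-summand in its bidual, but Lemma \ref{weak} depends on
the algebra. We do not know whether the theorem extends to all those spaces,
for example to $L_1/H^1_0$.

\end{document}
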